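\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\oo}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\mm}{\mathfrak m}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\newcommand{\head}[1]{\par\vspace{.4cm}\noindent{\it #1}\par\nopagebreak\vspace{.2cm}}
\newenvironment{claim}[1]{\par\medskip\noindent{\bf #1.}\ \slshape}{\par\medskip}
\newcommand{\pf}{\noindent{\it Proof.}\ }
\newcommand{\done}{\hfill$\square$\par\medskip}

\begin{document}

\begin{center}
{\Large\bf Stable bundles and universality of superpotentials}
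\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
The homology construction of $A_\infty$ algebras attaches a superpotential to
every holomorphic bundle on a projective Calabi-Yau threefold. We determine
which functions arise. Up to free and massive fields, they are exactly the
critical germs of polynomials over the smallest algebraically closed field of
definition of the threefold, and each comes from a slope-stable bundle. In
particular, every such germ with algebraic coefficients occurs on every
projective Calabi-Yau threefold.
\end{abstract}

\vspace{.6cm}

The tree-level superpotential of a B brane can be written to all orders in
terms of $A_\infty$ products \cite{Tom,Laz}. The formula starts from a brane and
returns a function. For building models the opposite direction matters as much:
given a compact Calabi-Yau threefold, which functions are superpotentials of its
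branes? One might expect the answer to depend in a complicated way on the
geometry. This note shows that, once free and massive fields are disregarded, it
depends only on the numbers needed to write down the equations of the threefold.

\head{$A_\infty$ and superpotentials}

Throughout, $X$ is a smooth complex projective threefold with a nowhere
vanishing holomorphic three-form $\Omega$ and with $H^1(\oo_X)=0$. Hence $H^1$
and $H^2$ vanish for all integer powers of an ample line bundle. For a
holomorphic bundle $E$, the string field action \cite{Wit} is
\[
 CS(\alpha)=\int_X\Omega\wedge\tr\Big(\frac12\,\alpha\wedge\bar\partial\alpha
 +\frac13\,\alpha\wedge\alpha\wedge\alpha\Big),\qquad
 \alpha\in\Omega^{0,1}(\End E).
\]
For harmonic $x\in H^1(\End E)$, let $\alpha(x)$ solve
$\alpha=x-\bar\partial^\dagger G(\alpha\wedge\alpha)$, with $G$ the Green
operator. The superpotential of \cite{Tom,Laz} is
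\begin{equation}\label{W}
 W_E(x)=CS(\alpha(x))=\sum_{n\ge2}\frac{\pm1}{n+1}\int_X\Omega\wedge
 \tr\big(x\wedge m_n(x,\ldots,x)\big),
\end{equation}
where the $m_n$ are Merkulov's products \cite{Mer} and the signs depend on
conventions.

Much is known about the general properties of (\ref{W}). It converges, and
$\alpha(x)$ restricted to its critical scheme is the miniversal deformation of
$E$ \cite{Laz,conv}. It can be computed by \v Cech methods \cite{AK}, and the
moduli spaces are even locally critical loci of algebraic functions
\cite{PTVV,BBJ}. Less is known about which functions occur. Thomas \cite{Tho}
found a stable bundle on a special threefold whose moduli space is the critical
scheme of $x^3+y^3$. Ferrari and Curto \cite{Fer} realized certain families of
potentials on noncompact threefolds, built anew for each potential. Vakil's
``Murphy's law'' \cite{Vak} says that many moduli spaces have every singularity
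defined over $\ZZ$, up to smooth factors. It does not cover sheaves on
Calabi-Yau threefolds, whose equations are forced to be the derivatives of a
single function. We will prove that this is the only restriction, apart from an
arithmetic one.

Let $k\subset\CC$ be an algebraically closed field of minimal transcendence
degree over which $X$ is defined, and fix a model $X_k$. For the Fermat quintic,
$k=\bar\QQ$. Scale $\Omega$ so that $\int_X\Omega\wedge$ maps $H^3(X_k,\oo)$
onto $k$. A {\it $k$-germ} is the germ of $f-f(z)$ at a complex critical point
$z$ of a polynomial $f\in k[x_1,\ldots,x_n]$. Two germs are {\it equivalent} if
they differ by a change of coordinates after we add to each some {\it free}
fields (variables on which it does not depend) and some {\it massive} ones (a
nondegenerate quadratic form in new variables). For convergent germs, formal and
convergent coordinate changes give the same notion \cite{Art}.

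\begin{claim}{Theorem}
Fix $X$ as above and an ample class on it.

(a) Every $k$-germ $f$ is equivalent to $W_E$ for some slope-stable vector
bundle $E$ on $X$. If $f$ has an isolated critical point and no quadratic part,
then $W_E=f(x_1,\ldots,x_n)$ in suitable local coordinates $x_1,\ldots,x_N$ on
$H^1(\End E)$.

(b) For every vector bundle $E$ on $X$, the germ $W_E$ is equivalent to a
$k$-germ.
\end{claim}

Part (a) is the main result. Part (b) is a version of the algebraicity theorem
of \cite{BBJ}, which we derive directly for the function (\ref{W}).

The proof of (a) evaluates no Feynman diagram. We first use K-theory to find a
family of curves, parametrized by the critical scheme of $f$, whose
Chern-Simons invariant is $f$. These curves may have many unwanted deformations.
We remove them by binding the curves to further branes, whose open strings act
as Lagrange multipliers. Finally we turn the bound state into a stable bundle.

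Minimality of $k$ enters through a theorem of Buium \cite{Bui}: if a derivation
of $k$ lifts to $\oo_{X_k}$, then $X_k$ descends to its field of constants. So
no nonzero derivation of $k$ lifts. Since also $H^0(T_X)=H^0(\Omega_X^2)=0$, we
obtain
\begin{equation}\label{rigid}
 \mathrm{Der}_\QQ(\oo_{X_k},\oo_{X_k})=0,\qquad H^3(X_k,\Omega^1_{X_k/\QQ})=0 .
\end{equation}
The second equation is the Serre dual of the first.

\head{Families and Chern-Simons classes}

A {\it base} is a ring $A=\CC[[t]]/J$ in finitely many variables, and
$\mm=(t)$. An {\it enlargement} of $A$ is a ring $A[[y_1,\ldots,y_r]]$. A {\it
family} is a perfect complex on $X\times\Spec A$. We call it {\it complete} if
every first order deformation of its closed fibre is induced by a tangent vector
of the base. Following Joyce \cite{Joy}, put
\[
 S(A)=\{h\in\mm/J^2:\ \partial h/\partial t_i\in J\ \hbox{ for all } i\}.
\]
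By Taylor's formula, substitutions that agree modulo the ideal of the new base
have the same effect on $h$. So $S(A)$ is functorial and independent of the
presentation. It vanishes when $A$ is smooth.

A family $\cE$ of bundles with closed fibre $E$ is given by an operator
$\bar\partial_E+\alpha(t)$, with $\alpha(0)=0$ and
$\bar\partial\alpha+\alpha\wedge\alpha\equiv0$ modulo $J$. Define its {\it
class} by
\[
 w(\cE)=CS(\alpha(t))\in S(A).
\]
The first variation of $CS$ is the curvature, which vanishes modulo $J$. This
shows that $w(\cE)$ lies in $S(A)$ and depends only on $\alpha$ modulo $J$. By
the Bianchi identity it is invariant under gauge transformations equal to $1$ at
$t=0$. It is additive in exact sequences, because the trace sees only the
diagonal blocks of a triangular operator. Thus $w$ is a homomorphism
$K_0(X\times\Spec A)\to S(A)$. It is natural in $A$ and is unchanged by twisting
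with a line bundle on $X$.

By naturality, $w$ vanishes on families pulled back from a smooth base. Examples
are constant families, families of line bundles on $X$, and a moving point. On a
smooth family of curves $\cD\subset X\times\Spec A$, every line bundle is defined
by a signed sum of sections. Therefore
\begin{equation}\label{line}
 w(\mathcal L)=w(\oo_\cD)\qquad\hbox{for every line bundle $\mathcal L$ on
 $\cD$.}
\end{equation}

The next lemma reduces an all-orders question to a first order one. Its first
assertion is Tougeron's lemma \cite{Tou}.

\begin{claim}{Lemma 1}
Let $f\in\mm^3$ and let $J$ be its Jacobian ideal. If $g-f\in J^2$, then $g$ and
$f$ differ by a change of coordinates. Consequently, if a complete family of
bundles over $\CC[[t]]/J$ has class $f$ and closed fibre $E$, then
$f=W_E\circ\kappa$ for a formal submersion $\kappa$.
\end{claim}

\pf Write $g-f=\nabla f^Tc\,\nabla f$. For a matrix $b(t)$, Taylor's formula
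gives
\[
 f(t+b\nabla f)=f+\nabla f^T\big(b+b^TH(t,b\nabla f)\,b\big)\nabla f ,
\]
where $H$ has no constant term. So $b+b^THb=c$ can be solved by $\mm$-adic
iteration. The substitution is invertible because $\nabla f\in\mm^2$.

A family of bundles is pulled back from the miniversal one by a formal map
$\kappa$, and completeness says that $\kappa$ is a submersion. The miniversal
family has class $W_E$ by (\ref{W}). Hence $W_E\circ\kappa-f\in J^2$, and the
first assertion applies. \done

\head{K-theory and curves}

We now look for a family of class $f$, without asking it to be complete. The
idea that $\ch_2$ governs the superpotential comes from \cite{PTVV}. Cyclic
homology is used to deform cycles in, for example, \cite{BEK}.

For $Y$ of finite type over $k$, let $\dR_Y$ and $\dR_{Y/\QQ}$ be the global
sections of the Hodge-completed derived de Rham complexes over $k$ and $\QQ$,
with Hodge filtration $F$. We use three known results.

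\begin{itemize}
\item[(A)] Let $Y$ be embedded in a smooth variety with ideal $I$. There is a
natural filtered map from $\dR_Y$ to the de Rham complex of the formal
completion, filtered by $F^p=(I^p\to I^{p-1}\Omega^1\to\cdots)$. If filtrations
are forgotten it is a quasi-isomorphism \cite{Bha}. So $\dR_Y$ computes algebraic
de Rham cohomology and satisfies cdh descent. On $\mathrm{gr}^1$ the map is the
truncation of the cotangent complex to degrees $-1,0$. Hence, for affine $Y$,
\[ H^0(\dR_Y/F^2)=\{h \bmod I^2:\ dh\in I\Omega^1\}. \]
\item[(B)] Negative cyclic homology over $\QQ$ decomposes naturally as
$HN(Y)\simeq\prod_pF^p\dR_{Y/\QQ}[2p]$. The Chern character therefore has a
component $\ch_2\in H^4(F^2\dR_{Y/\QQ})$. With a suitable rational normalization,
it gives the usual de Rham class on smooth varieties \cite{HN}.
\item[(C)] The fibre of $K\to HN$ satisfies cdh descent \cite{CHSW}. Hence an
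element of $HN_0(Y)$ that vanishes in the cdh sheafification $L_{cdh}HN(Y)$
comes from $K_0(Y)$.
\end{itemize}
By resolution of singularities, every $Y$ is smooth locally in the cdh topology.

Let $Z$ be affine of finite type over $k$, let $z\in Z(\CC)$, and let
$A=\CC[[t]]/J$ be the completed local ring of $Z_\CC$ at $z$. Discarding all
differentials of functions on $X_k$ and applying $\int_X\Omega\wedge$ defines a
filtered map
\[ \rho:\dR_{X_k\times Z/\QQ}\longrightarrow\dR_Z[-3]. \]
By (A) and the formal Poincar\'e lemma we also have a map
\begin{equation}\label{toS}
 H^1(F^2\dR_Z)\longrightarrow H^1(J^2\to J\Omega^1\to\Omega^2\to\cdots)=S(A),
\end{equation}
where $h\in S(A)$ corresponds to $dh$.

\begin{claim}{Lemma 2}
For $\xi\in K_0(X_k\times Z)$, the image of $\rho(\ch_2\xi)$ in $S(A)$ is
$w(\xi)$, up to a universal sign.
\end{claim}

\pf Take four sections of $\oo_X(n)$ with no common zero, $n\gg0$. Tensoring with
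their Koszul complex shows that globally generated bundles generate $K_0$. So
let $\xi=[\cE]$, where $\cE$ is the pullback of the universal quotient by a map
$\phi$ to a Grassmannian $\mathrm{Gr}$.

Let $\mathcal A$ be the algebra of $C^\infty$ forms on $X$ with coefficients in
formal forms in $t$. Filter it by the powers of the ideal generated by $J$, the
$dt_i$ and the $(1,0)$-forms. This is the Dolbeault model of the filtered complex
in (A), completed at $z$, and $\rho$ acts on it by $\int_X\Omega\wedge$.

In a $C^\infty$ trivialization along $t$, lift the generating sections of $\cE$
from $A$ to $\CC[[t]]$. We get a lift $\tilde\phi$ of $\phi$ that is holomorphic
modulo $J$. Setting $\bar t=d\bar t=0$, it defines a filtered map
$\tilde\phi^*$ from forms on $\mathrm{Gr}$ to $\mathcal A$. This map computes
$\phi^*$. Indeed, $\phi^*$ is defined through the de Rham complex of the
completion of $X\times\Spf\CC[[t]]\times\mathrm{Gr}$ along the graph of $\phi$.
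Pullback by $(\mathrm{id},\tilde\phi)$ is a filtered map from that complex to
$\mathcal A$, and it extends both the Dolbeault inclusion and $\tilde\phi^*$.

Thus $\ch_2\cE$ is represented by $\frac12\tr R^2$, where $R$ is the curvature of
the pulled back Chern connection. The $(0,1)$ part of this connection is an
operator $\bar\partial_\alpha=\bar\partial_E+\alpha(t)$ that defines $\cE$ modulo
$J$. If $\beta$ is its $dt$ component, then
\[
 \int_X\Omega\wedge\tfrac12\tr R^2
 =\int_X\Omega\wedge\tr\big(R^{0,2}\wedge(d_t\alpha+\bar\partial_\alpha\beta)\big)
 =\pm\,d_t\,CS(\alpha).
\]
The term in $\beta$ vanishes by the Bianchi identity. \done

\begin{claim}{Proposition 3}
Let $f\in k[x_1,\ldots,x_n]$ have a critical point $z$ with $f(z)=0$. Over some
affine neighbourhood $Z$ of $z$ in the critical $k$-scheme of $f$, there is a
smooth family of connected curves $\cC\subset X_k\times Z$ with $w(\oo_\cC)=f$.
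\end{claim}

\pf We first construct a map
\[ \sigma:(\dR_Z/F^2)[-3]\longrightarrow\dR_{X_k\times Z/\QQ}/F^2,
\qquad \rho\sigma=\mathrm{id}, \]
natural in the $k$-scheme $Z$. Fix an affine cover of $X_k$, with \v Cech
differential $\delta$, and a cocycle $\gamma\in C^3(\oo)$ with
$\int\Omega\wedge\gamma=1$. Let $\omega_i$ be a basis of $\Omega^1_{k/\QQ}$. By
(\ref{rigid}) there are $\beta,\beta_i\in C^2(\Omega^1_{X_k/\QQ})$ with
$\delta\beta=d\gamma$ and $\delta\beta_i=\gamma\omega_i$.

For a polynomial $k$-algebra $R$, the complex $R\to\Omega^1_{R/k}$ is naturally
quasi-isomorphic to
\[
 R\oplus(R\otimes_k\Omega^1_{k/\QQ})\longrightarrow\Omega^1_{R/\QQ},\qquad
 (g,\textstyle\sum g_i\omega_i)\mapsto dg-\sum g_i\omega_i .
\]
The \v Cech complex of $\oo\to\Omega^1_{/\QQ}$ on $X_k\times\Spec R$ has
differential $(a,b)\mapsto(\delta a,\,da-\delta b)$. Define
\[
 \sigma(g,\textstyle\sum g_i\omega_i)=(g\gamma,\ g\beta+\sum g_i\beta_i),\qquad
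 \sigma(\omega)=(0,\gamma\omega).
\]
The differential of the first expression is
$(0,\gamma(dg-\sum g_i\omega_i))$, so $\sigma$ is a chain map. Since $\rho$ kills
$\beta$ and the $\beta_i$, we have $\rho\sigma=\mathrm{id}$. Simplicial polynomial
resolutions and Zariski descent extend $\sigma$ to all $Z$.

Composing $\sigma$ with the boundary map to $F^2$ and using (B) gives a natural
map $\dR_Z/F^2\to HN(X_k\times Z)$. As a functor of $Z$,
$L_{cdh}HN(X_k\times Z)$ satisfies cdh descent. So the composite into it factors
through
\[ L_{cdh}(\dR/F^2)(Z)=R\Gamma_{cdh}(Z,\oo\to\Omega^1). \]
The $H^0$ of this complex is contained in $H^0_{cdh}(Z,\oo)$.

Now let $Z$ be a connected affine neighbourhood of $z$ in the critical scheme. By
(A), $f$ is an element of $H^0(\dR_Z/F^2)$. As a function on $Z$ it is nilpotent,
so it vanishes in $H^0_{cdh}(Z,\oo)$. By (C), its image in $HN_0(X_k\times Z)$
lifts to some $\xi\in K_0$. By Lemma 2, after a change of sign if necessary,
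$w(\xi)=-f$.

Every bundle is a quotient of a sum of copies of $\oo_X(-n)$. So, modulo constant
classes, $\xi$ is the class of a bundle $\cE$ of rank $r\ge2$. Twist it to be
globally generated and ample on the fibres. On the fibre over $z$, $r-1$ general
sections become dependent along a curve. The curve is smooth because the next
degeneracy locus has codimension six, and it is nonempty and connected by
ampleness \cite{deg}. The sections can be chosen over $k$. After shrinking $Z$ we
get a smooth family $\cC$ and an exact sequence
\[
 0\to\oo^{r-1}\to\cE\to\det\cE\to\det\cE|_\cC\to0 .
\]
By (\ref{line}), $w(\oo_\cC)=-w(\cE)=f$. \done

\head{Cones and constraints}

From here on, a subscript $\epsilon$ denotes a first order deformation. We work
in the usual dg enhancement of $D^b(X)$. For $\varphi:P\to Q$, the obstruction to
deforming $\varphi$ along with its source and target is
\[
 o_\varphi:\Ext^1(P,P)\oplus\Ext^1(Q,Q)\to\Ext^1(P,Q),\qquad
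 (u,u')\mapsto u'\varphi-\varphi u .
\]

\begin{claim}{Lemma 4}
(a) If $o_\varphi$ is onto, every first order deformation of $\cone\varphi$ is the
cone of a deformation $P_\epsilon\to Q_\epsilon$ of $\varphi$.

(b) Let $P,Q$ be the closed fibres of families over $A$, and suppose that every
morphism $P\to Q$ extends over $A$. Then $\varphi$ has an extension over an
enlargement of $A$ with the following property. If $P_\epsilon,Q_\epsilon$ are
induced by a tangent vector of $A$, every deformation
$P_\epsilon\to Q_\epsilon$ of $\varphi$ is induced by a lift of that vector.
\end{claim}

\pf (a) Let $M=\cone\varphi$, with maps $i:Q\to M$ and $\pi:M\to P[1]$.
Deformations of the arrow $\varphi$ are governed by the fibre of
$R\Hom(M,M)\to R\Hom(Q,P[1])$. So we must show that $y=\pi ui\in\Ext^2(Q,P)$
vanishes for all $u\in\Ext^1(M,M)$. Now $y\varphi=0$ and $\varphi y=0$, so $y$ is
orthogonal to the image of $o_\varphi$ under Serre duality. Hence $y=0$.

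(b) Take $\Phi+\sum y_i\Phi_i$, where $\Phi$ extends $\varphi$ and the $\Phi_i$
extend a basis of $\Hom(P,Q)$. Two deformations $P_\epsilon\to Q_\epsilon$ of
$\varphi$ differ by an element of $\epsilon\Hom(P,Q)$. \done

Our constraints will say that certain curves continue to meet. A {\it diagram}
over $A$ consists of finitely many smooth families of connected curves
$\cD_a\subset X\times\Spec A$ with distinct closed fibres $D_a$, together with a
set of pairs $\{a,b\}$, called {\it edges}, for which $\cD_a\cap\cD_b$ is flat
over $A$. Nothing is assumed about the intersections of other pairs.

A {\it motion} of the diagram is a collection of normal fields
$v_a\in H^0(N_{D_a})=\Hom(I_a,\oo_{D_a})$ such that, for every edge,
\begin{equation}\label{edge}
 v_a(h)=v_b(h)\ \hbox{ on the scheme } D_a\cap D_b,\qquad
 \hbox{for all local sections $h$ of } I_a\cap I_b .
\end{equation}
For an edge, the sequence
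$0\to\oo_{\cD_a\cup\cD_b}\to\oo_{\cD_a}\oplus\oo_{\cD_b}\to\oo_{\cD_a\cap\cD_b}\to0$
shows that the union is flat with reduced closed fibre. So every tangent vector
of $A$ induces a motion. The diagram is {\it complete} if all motions arise in
this way.

Most of our curves will be base curves of pencils. Let $L$ be very ample and
$V=H^0(L)$. For a pencil $\ell\subset V$ with one-dimensional base scheme
$D_\ell$, the Koszul complex and the vanishing of intermediate cohomology give
\begin{equation}\label{pencil}
 H^0(I_{D_\ell}\otimes L)=\ell,\qquad H^0(N_{D_\ell})=\Hom(\ell,V/\ell).
\end{equation}
They also show that $D_\ell$ is connected, and that a section of $L$ vanishing on
the finite base scheme of a net belongs to that net.

\begin{claim}{Proposition 5}
Given a complete diagram over $A$ and integers $n_a$, there is a complete family
of complexes over an enlargement of $A$ whose class is $\sum n_aw(\oo_{\cD_a})$.
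\end{claim}

\pf We test each edge in its own cohomological degree, so that accidental
intersections play no role. Auxiliary curves, the {\it anchors}, carry the
positions of the $D_a$ from one degree to the next.

{\it Step 1: anchors.} Call each $D_a$, and each union $D_a\cup D_b$ along an
edge, a {\it test curve}. The normal fields of the test curves containing $D_a$
span a finite-dimensional space of rational normal fields on $D_a$.

Take a general point $q\in D_a$ and a general pencil through $q$. Its base curve
$B_q$ is smooth. It meets $\bigcup D_b$ only at $q$, where the two form a node,
and it misses the anchors chosen before. The covector at $q$ that kills both
tangent lines is a general conormal vector of $D_a$. Choose enough anchors $B_q$,
at least one, that evaluation of these covectors is injective on the space above.
Do this for every $a$.

Enlarge $A$ by the moduli of the pairs (point of $\cD_a$, pencil through it). Let
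$B$ be the disjoint union of the anchors, and let $B^\circ$ be $B$ minus the
points $q$. Choose a sequence $Y_0=B,Y_1,\ldots,Y_m$ in which each term is $B$ or
the union of $B$ with one test curve. We require that every test curve occur, and
that of any two consecutive terms at least one be $B$. All the $Y_j$ move in flat
families over $A$. We claim:
\begin{quote}
$(*)$ If $v_j\in H^0(N_{Y_j})$, $0\le j\le m$, agree on $B^\circ$, then they are
induced by one tangent vector of $A$.
\end{quote}

Near a point $q$ choose coordinates $(h,x,y)$ with $B=\{h=x=0\}$ and
$D_a=\{h=y=0\}$. If $Y_j\supset D_a$, its ideal there is $(h,xy)$. On $B$ we have
$v_j(xy)=y\,v_0(x)$, so $v_j(xy)$ vanishes at $q$. Hence $v_j$ restricts to a
regular normal field of the test curve. Moreover $v_j(h)(q)=v_0(h)(q)$ does not
depend on $j$. By the choice of anchors, all these fields restrict to one and the
same $v_a$ on $D_a$.

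Each $v_a$ is regular because $D_a$ is a test curve, and (\ref{edge}) holds
because $D_a\cup D_b$ is one. So $(v_a)$ is a motion, and it comes from a tangent
vector of the original base. The equality $v_a(h)(q)=v_0(h)(q)$ says that
$v_a(q)$ and $v_0(q)$ lift to a common vector in $T_qX$. By (\ref{pencil}), $v_0$
is then induced by the anchor moduli. Normal fields of reduced curves are
determined by their generic values, so $(*)$ follows.

{\it Step 2: the bound state.} For a line bundle $G$ on $Y_j$ there is an exact
sequence
\begin{equation}\label{pic}
 0\to H^1(\oo_{Y_j})\to\Ext^1_X(G,G)\to H^0(N_{Y_j})\to0 .
\end{equation}
We construct line bundles $G_j$ on $Y_j$ and complexes
\[
 M_0=G_0,\qquad M_j=\cone\big(\varphi_j:M_{j-1}\to G_j[j+1]\big)[-1].
\]
Thus $M_j$ has cohomology sheaves $G_0,\ldots,G_j$ in degrees $0,\ldots,-j$. They
will have the following property:
\begin{quote}
$(**)$ Every first order deformation of $M_j$ is obtained by the same cones from
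deformations of the $G_i$ and $\varphi_i$, and the resulting normal fields
$v_0,\ldots,v_j$ agree on $B^\circ$.
\end{quote}

Start with any $G_0$. Suppose that $M=M_{j-1}$ has been constructed, and let
$\iota:G_{j-1}[j-1]\to M$ be the inclusion of its lowest cohomology sheaf. The
rest of $M$ lies in higher degrees. So for any sheaf $G$, $\iota$ induces
\begin{equation}\label{low}
 \Hom(G,G_{j-1})\cong\Hom(G[j-1],M),\qquad
 \Ext^1(G,G_{j-1})\hookrightarrow\Ext^1(G[j-1],M).
\end{equation}
By $(**)$, each $u\in\Ext^1(M,M)$ induces a deformation $\bar u$ of $G_{j-1}$. It
is characterized by $u\iota=\iota\bar u$. Hence $\bar u$ and its normal field
$v_{j-1}$ are linear in $u$.

As $u$ and $v_j\in H^0(N_{Y_j})$ vary, the differences $v_{j-1}-v_j$ form a
finite-dimensional space of normal fields on $B^\circ$. Choose a basis
$\theta_1,\ldots,\theta_s$ of its dual, consisting of conormal vectors at distinct
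points $q_1,\ldots,q_s\in B^\circ$. Take a line bundle $\Lambda_0$ on $B$ with no
cohomology, and put $\Lambda=\Lambda_0(\sum q_r)$. Then
\[ H^1(\Lambda)=0,\qquad H^0(\Lambda)\cong\textstyle\bigoplus_r\Lambda|_{q_r}
\cong\CC^s . \]
The sheaf $\mathcal Hom(G_j,G_{j-1})$ is the line bundle
$G_{j-1}|_B\otimes G_j^{-1}|_B$, twisted down by the nodes on $B$ if
$Y_{j-1}\ne B$. Every line bundle on $B$ extends to $Y_j$, so we can choose $G_j$
to make this sheaf $\Lambda$.

For $G=G_j$, the right-hand groups in (\ref{low}) are Serre dual to
$\Ext^1(M,G_j[j+1])$ and $\Hom(M,G_j[j+1])$ respectively. On $B^\circ$ we have
$\mathcal Ext^1(G_j,G_{j-1})=N_B\otimes\Lambda$. So $\sum_r\theta_r$ is a linear
form on $\Ext^1(G_j,G_{j-1})$. Extend it to $\Ext^1(G_j[j-1],M)$, and let
$\varphi_j$ be the corresponding morphism.

Serre duality over $\CC[\epsilon]$ makes the obstruction maps for morphisms in
opposite directions adjoint. Let $u'\in\Ext^1(G_j,G_j)$ have normal field $v_j$,
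and let $y\in H^0(\Lambda)$. Then
\[
 \langle o_{\varphi_j}(u,u'),\iota y\rangle
 =\pm\langle\varphi_j,\iota(\bar uy-yu')\rangle
 =\pm\sum_r\theta_r(v_{j-1}-v_j)\,y(q_r).
\]
By our choices, $o_{\varphi_j}$ is onto, and its kernel is defined by
$v_j=v_{j-1}$ on $B^\circ$. Lemma 4(a) now gives $(**)$ for $M_j$. The sections
$y$ are the Lagrange multipliers, and $\Lambda$ was chosen to supply exactly one
for each independent constraint.

{\it Step 3: the family.} Line bundles on curves are unobstructed. So $G_j$
extends to the family of curves over an enlargement of $A$ whose new variables
span $H^1(\oo_{Y_j})$. The description of $\Lambda$ above extends it to a line
bundle of homomorphisms on the family of anchors. Since $H^1(\Lambda)=0$, every
morphism $G_j\to G_{j-1}$ extends over the base.

Suppose that $M_{j-1}$ has been extended by successive cones. By (\ref{low}),
every morphism $G_j[j-1]\to M_{j-1}$ extends. Equivalently, in the minimal free
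complex computing the relative $R\Hom$, the differential from degree $0$ to degree
$1$ vanishes. By relative Serre duality, its transpose is the corresponding
differential for $R\Hom(M_{j-1},G_j[j+1])$. So every morphism
$M_{j-1}\to G_j[j+1]$ extends too, and we extend $\varphi_j$ by Lemma 4(b).

The resulting family with closed fibre $M_m$ is complete. Given a deformation of
$M_m$, $(**)$ and $(*)$ provide a tangent vector inducing the normal fields $v_j$.
By (\ref{pic}) we can adjust it to induce the deformations of the $G_j$. By Lemma
4(b) we can then adjust it to induce those of $\varphi_1,\ldots,\varphi_m$ in
turn.

{\it Step 4: the class.} The class of the family is $\sum(-1)^jw(G_j)$, where
$G_j$ now stands for its extension. Two components of $Y_j$ meet in a relative
divisor on a smooth family of curves, which contributes zero by (\ref{line}). The
anchors are pulled back from a Grassmannian and also contribute zero. Hence
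$w(G_j)=\sum_{D_a\subset Y_j}w(\oo_{\cD_a})$. In Step 1 we are free to append
further terms $B\cup D_a$ in even or odd positions, separated by copies of $B$. So
any coefficients $n_a$ can be obtained. \done

\head{Pencils and arithmetic}

It remains to express the equations of $Z$ by incidences of curves. We use von
Staudt's constructions of sum and product, as in the universality theorems of
Mn\"ev and Vakil \cite{Mne,Vak}. Two further things are needed here: the
configuration must be tied to the given curves $\cC$, and it must fix the
constants of $k$.

\begin{claim}{Proposition 6}
Let $Z$ be of finite type over $k$, let $z\in Z(\CC)$, and let $A$ be the completed
local ring of $Z_\CC$ at $z$. Every smooth family of connected curves
$\cC\subset X_k\times Z$ belongs to a complete diagram over an enlargement of $A$.
\end{claim}

\pf We may replace $Z$ by affine \'etale neighbourhoods of $z$ over $k$. Write
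$C=\cC_z$. Choose a very ample $L$ whose sections separate $1$-jets at any eight
points, and a general eight-dimensional subspace $U\subset V=H^0(L)$, both over
$k$. Then $U$ embeds $X$ in $\PP^7$. Sections singular at eight points have
codimension at least $32-24=8$ in $V$. So every nonzero member of $U$ defines a
surface with finitely many singular points. We regard sections as points, and
pencils as lines, of $\PP(V)$.

{\it Step 1: measuring pencils.} For $q\in X(k)$, take two general pencils
$\lambda,\lambda'\subset U$ through $q$, defined over $k$. Their base curves are
smooth and meet only in the reduced point $q$. Up to scale, exactly one member of
$\lambda+\lambda'$ is singular at $q$. It is a general conormal vector of
$X\subset\PP^7$ at $q$. Choose finitely many triples $(q,\lambda,\lambda')$ so that
evaluation of these covectors is injective on $H^0(N_{X/\PP^7})$. Put the constant
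curves $D_\lambda,D_{\lambda'}$ in the diagram, joined by an edge.

Next take $q\in C$ and a general pencil $\lambda\subset U$ through $q$. Then
$D_\lambda$ is smooth and $D_\lambda\cap C$ is the reduced point $q$. The covector
killing both tangent lines is a general conormal vector of $C$. Choose finitely
many pairs $(q,\lambda)$ so that evaluation of these covectors is injective on
$H^0(N_C)$. The space of such pairs is smooth over $Z$, so we can take them to
extend to sections over an \'etale neighbourhood. Put $\cC$ and these families
$\cD_\lambda$ in the diagram, and join each $\cD_\lambda$ to $\cC$.

All the intersections along these edges are sections, hence flat. We call the
pencils of this step {\it measuring} pencils.

{\it Step 2: marked points.} Choose a general basis $e_0,\ldots,e_7$ of $U$ over
$k$. After shrinking $Z$, each measuring pencil is spanned by two vectors
\[ p(a)=e_0+a_1e_1+\cdots+a_7e_7,\qquad a_i\in\oo(Z). \]
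Choose a finitely generated field $k_0$ with algebraic closure $k$, and a model
$Z_0$ of $Z$ over $k_0$ on which all these $a_i$ are defined. Let
$\Sigma_0\subset\oo(Z_0)$ be a finite set containing $0$, $1$, these $a_i$,
generators of the field $k_0$, and generators of the $k_0$-algebra $\oo(Z_0)$.

The ideal of relations over $\ZZ$ among the elements of $\Sigma_0$ is finitely
generated. Write each generator as an equality of two polynomials with
nonnegative coefficients. Evaluate both sides one addition or multiplication at a
time. Let $\Sigma$ consist of $\Sigma_0$ and all the values so obtained. The {\it
marked points} are
\[ p(a)\quad(a\in\Sigma^7),\qquad e_i,\qquad e_i-e_j\qquad(1\le i,j\le7,\ i\ne j),
\]
regarded as $A$-points of $\PP(V)$. Different marked points may coincide at $z$,
so we represent them indirectly.

{\it Step 3: auxiliary pencils.} For each marked point $p$, choose two lines
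$m_p,m'_p$ through it. For each pair of marked points that are distinct at $z$, let
$\mu$ be the line they span, and choose two planes containing $\mu$. In each such
plane $\Pi$ choose two lines $n_\Pi,n'_\Pi$. Choose also a line
$\ell_{p,\Pi}\subset\Pi$ through each marked point $p$ that lies on $\mu$ over $A$.

These choices form a tower of projective bundles over $\Spec A$. Enlarge $A$ by
completing it at a general point of the closed fibre. All the lines are then
distinct at the closed point. Each auxiliary line is a general line through some
point of $\PP(U)$; for $n_\Pi$ this point is $n_\Pi\cap\mu$. Its base curve is
therefore a general hyperplane section of a surface with finitely many singular
points, and is smooth.

Add these base curves to the diagram, with the following edges:
\begin{itemize}
\item $\{m_p,m'_p\}$ and $\{n_\Pi,n'_\Pi\}$;
\item $\ell_{p,\Pi}$ with each of $m_p,m'_p,n_\Pi,n'_\Pi$;
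\item each measuring pencil with $m_p$ and $m'_p$, for its two spanning points $p$.
\end{itemize}
In each case the two lines meet over $A$. So the two curves intersect in the base
scheme of a net. This is a finite relative complete intersection, hence flat.

{\it Step 4: a motion preserves collinearity.} Consider any motion of this diagram.
By (\ref{pencil}) it deforms each line. Suppose that $\ell,m$ are joined by an edge
of Step 3, and let $s$ span $\ell\cap m$. Condition (\ref{edge}) with $h=s$ says
that the two variations of $s$ agree on the base scheme of $\ell+m$. Their
difference therefore lies in $\ell+m$. This means that $\ell_\epsilon$ and
$m_\epsilon$ still meet.

In particular, the deformations of $m_p,m'_p$ meet in a point $p_\epsilon$, and
those of $n_\Pi,n'_\Pi$ span a plane $\Pi_\epsilon$. If $\ell$ is joined to both
$m_p$ and $m'_p$, then $\ell_\epsilon$ passes through $p_\epsilon$, because
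$(\ell+m_p)\cap(\ell+m'_p)=\ell$. The deformation of $\ell_{p,\Pi}$ lies in
$\Pi_\epsilon$, because it meets those of $n_\Pi$ and $n'_\Pi$ in two distinct
points. Hence $p_\epsilon\in\Pi_\epsilon$.

The two deformed planes belonging to $\mu$ intersect exactly in the line spanned by
the deformations of the two points defining $\mu$. So every marked point that lies
on $\mu$ over $A$ stays on the deformed line.

{\it Step 5: a motion defines a derivation.} Choose generators
$\tilde e_i=e_i+\epsilon g_i$ of the deformed points $e_0,\ldots,e_7$, with
$g_i\in V$. Scale them so that $e_0+e_i$ deforms to $\tilde e_0+\tilde e_i$. If
$a,a'$ differ only in the $i$-th entry, then $p(a),p(a'),e_i$ are collinear.
Changing one entry at a time, we find that $p(a)$ deforms to
\begin{equation}\label{grid}
 \tilde e_0+\sum_i\big(a_i(z)+\epsilon\,\tau_i(a_i)\big)\tilde e_i ,
\end{equation}
for functions $\tau_i:\Sigma\to\CC$ with $\tau_i(0)=\tau_i(1)=0$.

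The point $e_i-e_j$ lies on the line through $e_i,e_j$ and on the line through
$e_0+e_i,e_0+e_j$. So it deforms to $\tilde e_i-\tilde e_j$. Now consider the
collinear triples
\begin{gather*}
 (e_i-e_j,\ \ e_0+ae_i,\ \ e_0+ae_j),\\
 (e_1-e_2,\ \ e_0+ae_1+be_2,\ \ e_0+(a+b)e_1),\\
 (e_0,\ \ e_0+e_1+be_2,\ \ e_0+ae_1+abe_2).
\end{gather*}
The first shows that all the $\tau_i$ equal one function $\tau$. The others give
\[ \tau(a+b)=\tau(a)+\tau(b),\qquad \tau(ab)=a(z)\tau(b)+b(z)\tau(a), \]
whenever the arguments lie in $\Sigma$. By the construction of $\Sigma$, $\tau$ is
the restriction of a derivation $\ZZ[\Sigma_0]\to\CC$ at $z$. This extends to the
localization $\oo(Z_0)$. It then extends to $\oo(Z)$, since $k/k_0$ is separable
algebraic.

{\it Step 6: the derivation is $k$-linear.} For a homogeneous polynomial $\Phi$ over
$k$ in eight variables, let $\Phi_j$ be its partial derivatives, and let $\Phi^\tau$
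be the result of applying $\tau$ to its coefficients. Put
\[ \eta(\Phi)=\Phi^\tau(e)+\sum_{j=0}^7\Phi_j(e)\,g_j\ \in H^0(L^{\deg\Phi}). \]
This is a derivation. Its restriction to the ideal of $X$ is a section of
$N_{X/\PP^7}$.

Take one of the triples $(q,\lambda,\lambda')$ of Step 1, and let $q_j\in k$ be
homogeneous coordinates of $q$. Each of the four spanning vectors $\sum a_je_j$ has
coefficients in $k$, and $\sum a_jq_j=0$. Applying $\tau$ to this equation and using
(\ref{grid}), we see that the variation of the vector has value
\[ \sum_ja_j\big(g_j(q)-\tau(q_j)\big) \]
at $q$. This expression is linear in $a$.

Write the member of $\lambda+\lambda'$ singular at $q$ as $s+s'$. The covector
$ds=-ds'$ at $q$ kills both tangent lines, so it is the differential of a local
equation $h$ vanishing on both curves. Condition (\ref{edge}) for $h$ says that the
variations of $s$ and $s'$ add up to zero at $q$. The coefficients of $s+s'$ are
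$\Phi_j(q)$ for some equation $\Phi$ of $X$. Applying $\tau$ to $\Phi(q)=0$, we get
\[ 0=\sum_j\Phi_j(q)\big(g_j(q)-\tau(q_j)\big)=\eta(\Phi)(q). \]

By the choice of the triples, $\eta$ kills the ideal of $X$. It therefore induces a
derivation $\oo_{X_k}\to\oo_{X_k}\otimes_k\CC$ extending $\tau|_k$, and this must
vanish by (\ref{rigid}). So $\tau|_k=0$ and $e_ig_j=e_jg_i$. The ratio $g_i/e_i$ is
then a global function, hence constant. Thus $\tau$ is a tangent vector of $Z_\CC$
at $z$, and by (\ref{grid}) the marked points move exactly as they do along $\tau$.

{\it Step 7: completeness.} Subtract the motion induced by a lift of $\tau$ to the
enlarged base. The marked points are now fixed, and so are the measuring pencils. By
(\ref{edge}), the normal field of $C$ is killed by the covectors chosen in Step 1, so
it vanishes. By Step 4, what remains is a first order variation of the choices made
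in Step 3. This is induced by a tangent vector of the base. \done

\head{Stable bundles and superpotentials}

We can now prove the Theorem.

\medskip\noindent{\it Proof of (a).} The critical values of $f$ lie in $k$, so we may
assume $f(z)=0$. Let $A$ be the completed local ring of the critical scheme at $z$.
Take $\cC$ from Proposition 3 and a complete diagram containing it from Proposition
6. Apply Proposition 5 with coefficient $1$ for $\cC$ and $0$ for the other curves.
We obtain a complete family of complexes of class $f$ over an enlargement of $A$.

Let $M$ be its closed fibre, and let $P$ be a shifted sum of copies of $\oo_X(-n)$
with $\Ext^i(P,M)=0$ for $i>0$. Both parts of Lemma 4 apply to any map $P\to M$. So
its cone again belongs to a complete family of class $f$. We use this operation in
three ways.

First, suppose that $M$ has Tor-amplitude $[a,b]$ with $a<b$. For $n\gg0$, take a map
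$\oo_X(-n)^r[-b]\to M$ that is onto on the cohomology sheaf in degree $b$. Its cone
has amplitude $[a,b-1]$. Repeating this, we reach a shifted vector bundle $E'[j]$.
One or two more such steps ensure that $j$ is odd and that $E'$ has rank $r\ge2$.

Second, take a general map $\oo_X(-n)^{r-1}\to E'$ with $n\gg0$. As in Proposition 3,
its cokernel is $\mathcal I=I_{C'}\otimes L'$, with $C'$ a smooth connected curve and
$L'$ a line bundle.

Third, for $n\gg0$ let
\begin{equation}\label{ker}
 E=\ker\big(H^0(\mathcal I(n))\otimes\oo_X(-n)\to\mathcal I\big),
\end{equation}
where $\oo_X(1)$ is a very ample multiple of the given class. It is locally free,
since $\mathcal I$ has projective dimension one. Rekuski \cite{Rek} proved that the
kernel (\ref{ker}) is slope-stable for $n\gg0$, for every torsion-free sheaf
$\mathcal I$ of rank one on a smooth projective variety. The last cone is $E[j+1]$,
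an even shift. So $E$ belongs to a complete family of bundles of class $f$.

By the splitting lemma, $f$ is the sum of a germ $f_1\in\mm^3$ and a nondegenerate
quadratic form in other variables. Then $A$ is the Jacobian ring of $f_1$, and
$f=f_1$ in $S(A)$. Regard $f_1$ as a function of the enlargement variables as well.
Lemma 1 gives $f_1=W_E\circ\kappa$ with $\kappa$ a submersion, which is the required
equivalence.

Suppose finally that $f=f_1$ has an isolated critical point. Let $\pi$ be the
projection forgetting the enlargement variables. Vector fields along the fibres of
$\kappa$ annihilate $f\circ\pi$, whereas a vector field annihilating $f$ must vanish
at the origin. Hence $\ker d\kappa\subset\ker d\pi$ at the origin. For a section $s$
of $\kappa$, the map $\pi s$ is then a submersion, and $W_E=f\circ\pi s$. \done

\noindent{\it Proof of (b).} Take an affine smooth chart $Z$ over $k$ of the stack of
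bundles on $X_k$, with universal bundle $\cE$ and a point $z\in Z(\CC)$ giving $E$.
Near $z$, embed $Z$ in a smooth affine $k$-variety $\tilde Z$ with the same tangent
space at $z$. By versality, in the completion of $\tilde Z_\CC$ at $z$, the ideal $J$
of $Z$ is the Jacobian ideal of $W_E\circ\kappa$ for a submersion $\kappa$. Moreover
$w(\cE)=W_E\circ\kappa$.

The map $H^1(F^2\dR_Z)\to H^1(\dR_Z)$ is zero. Indeed, by (A) it factors through the
cdh sheafification of $F^2\dR$, which lies in degrees at least two. So
$\rho(\ch_2\cE)$ is the boundary of an element of $H^0(\dR_Z/F^2)$. By (A), that
element is represented by a regular function on $\tilde Z$. Lemma 2 therefore gives a
regular function $h$, defined over $k$, with $W_E\circ\kappa\equiv h-h(z)$ modulo
$J^2$. By Lemma 1, $W_E$ is equivalent to the germ of $h-h(z)$.

Near $z$, write $\tilde Z$ as a transverse intersection $\{r_i=0\}$ in an affine
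space, and extend $h$ to a polynomial. The polynomial $h+\sum y_ir_i$ has a critical
point over $z$, where its germ differs from that of $h|_{\tilde Z}$ by massive
fields. \done

Let us draw three consequences. The first concerns the series (\ref{W}). Taking
$f=x^{n+1}$, we find on every $X$, for every $n\ge2$, a stable bundle for which
$m_2,\ldots,m_{n-1}$ contribute nothing to (\ref{W}) while $m_n$ does. Its moduli
space has a component of generic multiplicity $n$. So even on a fixed quintic, no
finite number of terms of (\ref{W}) decides for all stable branes whether they are
obstructed.

The second concerns curves. The bundle (\ref{ker}) is, up to shift, a spherical twist
of $\mathcal I$, so the two have the same deformation space; the same device is used
in \cite{Tho}. Since $H^1(\oo_X)=0$, this is also the deformation space of
$C'\subset X$ \cite{MNOP}. Thus the critical scheme of every $k$-germ occurs, up to
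smooth factors, in the Hilbert scheme of smooth connected curves on $X$.

The third is that superpotentials detect $k$. For $c\ne0,1$,
\[ xy(x-y)(x-cy)\ \hbox{ is equivalent to some $W_E$ on $X$ if and only if }\ c\in k .
\]
One direction is part (a). For the other, suppose that $c\notin k$ and that this germ
is equivalent to a germ of $f\in k[x]$, as part (b) would require. Conjugating by
automorphisms of $\CC$ over $k$, we find the same for every $c'\notin k$, at other
critical points of $f$. The equivalence class determines the four lines up to linear
maps, so uncountably many classes occur. Each occurs on an open subset of the critical
set, because the quartic has an isolated critical point. This contradicts second
countability. Two threefolds therefore have the same superpotentials, up to
equivalence, exactly when they have the same field $k$.

Some questions are left open. The construction gives no useful bound on the rank, the
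Chern classes or the number of free fields, and tadpole conditions would constrain the
first two. We do not know whether the free fields can always be removed. Finally, we
have treated (\ref{W}) as a function of commuting fields. For stacks of branes the
same products define a noncommutative potential, and classifying these is a finer
problem.

\end{document}
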